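\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hs}{\mathcal H}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Sharp stability for capillary drops]{Rigidity and sharp quantitative stability with bubbling for capillary drops under gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a drop in the half-space, with or without gravity, whose mean curvature and contact angle satisfy the equilibrium conditions up to an error $\delta$ in $L^1$. We prove that it lies within distance $C\delta$ of a finite union of equilibrium drops. The linear rate is optimal. The result holds in every dimension $n\ge2$ and for every contact angle in $(0,\pi)$, and the only geometric assumption is a bound on the size of the drop.
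\end{abstract}

\maketitle

\section{Introduction}

Alexandrov \cite{Ale} proved by reflection that closed embedded hypersurfaces of constant mean curvature are round spheres. Wente \cite{Wen} extended the method to liquid drops on a horizontal plane under gravity and showed that they are rotationally symmetric. Without gravity they are spherical caps, and this case also has an integral proof \cite{JXZ}. We refer to \cite{Finn} for the physical background.

The stability of Alexandrov's theorem has been studied in two regimes. Under conditions that force a single sphere, sharp estimates are due to Ciraolo--Vezzoni \cite{CV}, Krummel--Maggi \cite{KM} and Magnanini--Poggesi \cite{MP}. Without such conditions, several spheres joined by small necks may appear. This bubbling was described by Ciraolo--Maggi \cite{CM} for uniformly small deviations, by Delgadino--Maggi--Mihaila--Neumayer \cite{DMMN} for $L^2$-small deviations under a positive lower bound on the mean curvature, and by Julin--Niinikoski \cite{JN} for $L^n$-small deviations.

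For capillary hypersurfaces, Jia--Lu--Xia--Zhang \cite{JLXZ} bounded the difference between the exterior and interior radii by the power $1/(n+1)$ of the $L^1$-deviation of the mean curvature. They require an exactly constant angle $\theta\le\pi/2$, a uniform interior cone condition and a uniform exterior spherical cap condition. Bubbling into caps and balls was treated by Jia--Zhang \cite{JZ} for $L^n$-small deviations. These works concern weightless drops. They rest on Reilly's formula or the Heintze--Karcher inequality, whose equality cases do not include drops under gravity.

The purpose of this paper is to obtain the optimal rate for all angles, with gravity and bubbling, and without uniform regularity assumptions.

Let $n\ge2$. We write $y=(x,z)\in\R^n\times\R$ and $\R^{n+1}_+=\{z>0\}$, and call $\{z=0\}$ the floor. A \emph{drop} is a bounded open set $\Omega\subset\R^{n+1}_+$ such that $\Sigma=\overline{\partial\Omega\cap\R^{n+1}_+}$ is a smooth compact embedded hypersurface meeting the floor transversally along its boundary $\Gamma$. It may be disconnected, and $\Gamma$ may be empty. Let $T$ be the wetted part of the floor, $\nu=(\nu_x,\nu_z)$ the outer normal and $H=\dv_\Sigma\nu$. The contact angle $\tilde\theta$ is given by $\cos\tilde\theta=\nu_z$ on $\Gamma$.

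Fix an angle $\theta\in(0,\pi)$ and a gravity constant $\kappa\ge0$. For a pressure $\lambda\in\R$, set $h=\lambda-\kappa z$ and
\[
\delta=\delta(\Omega,\lambda)=\int_\Sigma|H-h|+\int_\Gamma|\cos\tilde\theta-\cos\theta|.
\]

\begin{definition}
A \emph{sessile drop} of pressure $\lambda$ is a convex drop, rotationally symmetric about a vertical axis, with $H=h$ and $\tilde\theta=\theta$. An \emph{equilibrium} of pressure $\lambda$ is a sessile drop or, if $\kappa=0$ and $\lambda>0$, any ball of radius $n/\lambda$ in $\R^{n+1}$. For equilibria $D_i$ we denote the free surface by $S_i$ and the wetted region by $T_i$. For a ball, $S_i=\partial D_i$ and $T_i=\emptyset$.
\end{definition}

For each $\lambda$ there is at most one sessile drop, up to horizontal translations (Proposition \ref{P:sessile}). Our first result says that Wente's theorem survives passage to limits.

\begin{theorem}\label{T:rigid}
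Let $\Omega_k\subset B_R$ be drops, let $\lambda_k\to\lambda$, and suppose that $\delta(\Omega_k,\lambda_k)\to0$. Then there are disjoint equilibria $D_1,\dots,D_L\subset\R^{n+1}_+$ of pressure $\lambda$, with $L\ge0$, such that along a subsequence
\[
1_{\Omega_k}\to\sum_i1_{D_i}\ \text{ in }L^1,\qquad \Hs^n\res\Sigma_k\rightharpoonup\sum_i\Hs^n\res S_i .
\]
\end{theorem}

The main result is the following estimate.

\begin{theorem}\label{T:main}
Given $n\ge2$, $\theta\in(0,\pi)$, $\kappa\ge0$ and $R>0$, there is a constant $C$ with the following property. For every drop $\Omega\subset B_R$ and every $|\lambda|\le R$, there are equilibria $D_1,\dots,D_L$ of pressure $\lambda$, with $L\ge0$, such that
\begin{equation}\label{main}
\Big\|1_\Omega-\sum_i1_{D_i}\Big\|_{L^1}+\Big\|1_T-\sum_i1_{T_i}\Big\|_{L^1}
+\sup_F\Big|\int_\Sigma F(y,\nu)-\sum_i\int_{S_i}F(y,\nu)\Big|\le C\,\delta(\Omega,\lambda).
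\end{equation}
The supremum is over all $1$-Lipschitz functions $F:\R^{n+1}\times\mathbb S^n\to[-1,1]$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] The rate is optimal. Perturb an equilibrium by the normal graph of $t\zeta$, where $\zeta\not\equiv0$ is supported in a small interior patch. Then $\delta\le Ct$, while the left side of \eqref{main} is at least $ct$.
\item[(ii)] Estimate \eqref{main} controls the volume, the area, the wetted region and the normals. It also shows that the $D_i$ overlap each other, or protrude below the floor, by a volume of at most $C\delta$.
\item[(iii)] A bound on the size cannot be omitted. For $\kappa=0$, long capped cylinders have bounded deficit.
\item[(iv)] The constant comes from a compactness argument and is not explicit. No estimate in Hausdorff distance is claimed, because thin spikes can have arbitrarily small deficit. We do not address the Serrin-type problem of \cite{JLXZ}.
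\end{itemize}
\end{remark}

The proofs use the part of $\Sigma$ that is visible from inside $\Omega$ along a pencil of lines. This part is a $BV$ graph, and it satisfies the equilibrium equation up to $\delta$ and a \emph{nonnegative} measure carried by the edges of the shadows. For horizontal lines we control this measure by testing the equation with the midpoints of chords. This is an infinitesimal form of continuous Steiner symmetrization \cite{Bro}, and an integral counterpart of the Alexandrov function of \cite{KKS}. For rays, we control it linearly by Minkowski's formula. The truncation estimates in Section \ref{S:stab} follow the method of Boccardo--Gallou\"et \cite{BG}.

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{S:prel} collects basic estimates and proves the nondegeneracy of sessile drops. Section \ref{S:rigid} contains the two integral identities and the proof of Theorem \ref{T:rigid}. Theorem \ref{T:main} is proved in Section \ref{S:stab}.

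\section{Preliminaries}\label{S:prel}

We use the following known results.
\begin{itemize}
\item[(A)] A sequence of integral varifolds with bounded masses and bounded first variations has a subsequence converging to an integral varifold \cite{All}.
\item[(B)] For Lipschitz $\phi\ge0$ we have $\|\phi\|_{L^{n/(n-1)}(\Sigma)}\le C\int_\Sigma(|\nabla\phi|+|H|\phi)+C\int_\Gamma\phi$ \cite{MS}.
\item[(C)] Let $\mathsf S$ be a compactly supported integrable field of nonnegative symmetric matrices on $\R^n$ whose divergence is a finite measure. Then $\int(\det\mathsf S)^{1/(n-1)}\le C\|\dv\mathsf S\|^{n/(n-1)}$ \cite{Ser}.
\item[(D)] If $h$ is smooth, bounded local minimizers in $BV$ of $\int\sqrt{1+|Db|^2}-\int hb$ are smooth in the interior \cite{Ger,Gia}.
\end{itemize}

\subsection{First variation}
From now on $\Omega\subset B_R$, $|\lambda|\le R$ and $\delta\le1$. For vector fields $X$ tangent to the floor, the divergence theorem gives
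\begin{equation}\label{fv}
\Big|\int_\Sigma\dv_\Sigma X-\cos\theta\int_T\dv_TX-\int_\Omega\dv(hX)\Big|\le\delta\sup_\Sigma|X| .
\end{equation}
Put $w=(n+1)h-\kappa z$. The choice $X=y$ gives Minkowski's formula
\begin{equation}\label{mink}
\Big|n\big(|\Sigma|-\cos\theta\,|T|\big)-\int_\Omega w\Big|\le R\,\delta .
\end{equation}
For an equilibrium the left side is zero.

\begin{lemma}\label{L:basic}
We have $|\Sigma|+|\Gamma|+\int_\Sigma|H|\le C$, and for Lipschitz $\phi\ge0$,
\begin{equation}\label{sob}
\|\phi\|_{L^{n/(n-1)}(\Sigma)}\le C\int_\Sigma(|\nabla\phi|+\phi)+C\delta\sup\phi .
\end{equation}
If $e$ is a unit vector and $\{\nu\cdot e=0\}$ is null in $\Sigma$, then
\begin{equation}\label{count}
\int_{e^\perp}\#\big(\Sigma\cap(\omega+\R e)\big)^{n/(n-1)}\,d\omega\le C .
\end{equation}
\end{lemma}

\begin{proof}
Since $|T|=\int_\Sigma\nu_z\le|\Sigma|$, \eqref{mink} bounds $|\Sigma|$, and hence $\int|H|$. The divergence theorem for $\phi E_{n+1}$, where $E_{n+1}$ is the vertical unit vector, gives $\int_\Gamma\phi\sin\tilde\theta\le\int_\Sigma(|\nabla\phi|+|H|\phi)$. Moreover $1\le C(\sin\tilde\theta+|\cos\tilde\theta-\cos\theta|)$. This bounds $|\Gamma|$, and with (B) it gives \eqref{sob}.

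Let $\nu'$ be the projection of $\nu$ to $e^\perp$, and set $\mathsf S(\omega)=\sum|\nu\cdot e|^{-1}(I-\nu'\otimes\nu')$, summed over $\Sigma\cap(\omega+\R e)$. For vector fields $X$ on $e^\perp$ we have $\int\mathsf S:\nabla X=\int_\Sigma\dv_\Sigma X$. Hence $\|\dv\mathsf S\|\le\int|H|+|\Gamma|$. Each summand has determinant $|\nu\cdot e|^{2-n}\ge1$. By Minkowski's determinant inequality, $(\det\mathsf S)^{1/n}$ is at least the number of summands, and (C) gives \eqref{count}.
\end{proof}

\subsection{Sessile drops}
A \emph{Jacobi field} of an equilibrium is a smooth normal variation which preserves, to first order, the equation $H=h$ and the contact angle, with $\lambda$ fixed. The following facts go back to the study of the profile equation in \cite[Chapter 3]{Finn}. We include a proof for all $n$.

\begin{proposition}\label{P:sessile}
For each $\lambda$ there is at most one sessile drop with a given axis. It is strictly convex. The set of pressures for which it exists is open, and the drop depends smoothly on $\lambda$. Its Jacobi fields are those of horizontal translations. The Jacobi fields of a ball are those of translations.
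\end{proposition}

\begin{proof}
The statement for balls is standard. Suppose first that $\kappa>0$, and scale so that $\kappa=1$. Put $u=\lambda-z$, let $r$ be the distance to the axis, and let $\nu_z=\cos\psi$. Near the apex, where $u=u_0>0$, the profile is the unique solution of
\begin{equation}\label{apex}
\sin\psi(r)=r^{1-n}\int_0^ru\,\rho^{n-1}d\rho,\qquad u(r)=u_0+\int_0^r\tan\psi\,d\rho .
\end{equation}
By the contraction principle it depends smoothly on $u_0$. In arclength it continues by
\[
r'=\cos\psi,\qquad u'=\sin\psi,\qquad \psi'=k:=u-(n-1)\frac{\sin\psi}{r}.
\]
The function $d=k-r^{-1}\sin\psi$ satisfies $(r^nd)'=r^n\sin\psi$. So $d>0$ and $k=(u+(n-1)d)/n\ge u_0/n$ while $\psi\le\pi$. Since $ur^n\ge r^nd$, the profile does not return to the axis before $\psi$ reaches $\pi$.

Next, $k'=\sin\psi-(n-1)d\cos\psi/r$. For $\psi<\pi/2$ we have $d=r^{-n}\int_0^r\rho^n\tan\psi\,d\rho\le r\tan\psi/(n+1)$. Thus $k$ is increasing. Taking $\psi$ as parameter, $u_\psi=\sin\psi/k$ gives $u(\pi)-u(\pi/2)\le u(\pi/2)-u_0$. Therefore
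\begin{equation}\label{half}
u(\psi)<2u(\pi/2)\qquad\text{for }\psi\le\pi .
\end{equation}

A dot denotes $\partial/\partial u_0$ at fixed $\psi$. Then
\[
\dot r_\psi=-\frac{\dot k\cos\psi}{k^2},\qquad \dot u_\psi=-\frac{\dot k\sin\psi}{k^2},\qquad \dot k=\dot u+(n-1)\frac{\dot r\sin\psi}{r^2},
\]
and $\dot u>0>\dot r$ for small $\psi$. We claim that $\dot u>0$ on $(0,\pi)$.

Otherwise let $\theta_1$ be the first zero. There $\dot u_\psi\le0$, so $\dot r\ge0$, and $\dot r>0$ by uniqueness for the linear system. On $(0,\min\{\theta_1,\pi/2\})$ the function $\dot r$ stays negative, since its derivative would be negative at a zero. Hence $\theta_1>\pi/2$.

The normal velocity $\phi=\dot r\sin\psi-\dot u\cos\psi$ is negative on $(0,\pi/2)$ and positive at $\theta_1$. At any of its zeros, $\phi_\psi=\dot u/\sin\psi>0$. So it changes sign exactly once, at some $\psi_1\ge\pi/2$.

Consider the drops $D$ of angle $\theta_1$ and pressure $\lambda=u(\theta_1)$, parametrized by $u_0$. At the given value, $\dot\lambda=0$. By \eqref{half}, the height $z_1=\lambda-u(\psi_1)$ is less than $\lambda/2$. The derivative of $|S|-\cos\theta_1|T|$ is $\int_Sh\phi$, so differentiating Minkowski's formula gives $\int_S(\lambda-2z)\phi=0$. Differentiating the vertical balance $|D|=\lambda|T|-\sin\theta_1|\Gamma|$ gives $\int_S\phi=|\Gamma|\,k\dot r>0$. Therefore
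\[
0\le\int_S(z_1-z)\phi=(z_1-\lambda/2)\int_S\phi<0,
\]
which proves the claim.

Thus $u_0\mapsto\lambda=u(\theta)$ has positive derivative. This gives uniqueness, openness and smooth dependence. A rotationally symmetric solution of the linearized equation that is regular at the apex is a multiple of $\phi$. It changes the contact angle on the fixed floor at the rate $-\dot u/u_\psi\neq0$, so it is not a Jacobi field. If $\kappa=0$, the same conclusions are clear for spherical caps, with vertical translation in place of $\phi$.

Finally, expand a Jacobi field in spherical harmonics about the axis. In degree one, translations provide the positive solution $\sin\psi$. If $\phi_l$ is a coefficient of degree $l\ge1$, integration by parts gives
\[
\int_S\sin^2\psi\,\Big|\nabla\frac{\phi_l}{\sin\psi}\Big|^2+\big(l(l+n-2)-(n-1)\big)\frac{\phi_l^2}{r^2}=0 .
\]
So $\phi_1$ is a multiple of $\sin\psi$, and $\phi_l=0$ for $l\ge2$.
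\end{proof}

\section{Integral identities and rigidity}\label{S:rigid}

\subsection{First exit functions}
We use two kinds of pencils of lines, with coordinates $(\omega,t)\in\N\times\R$.
\begin{itemize}
\item \emph{Parallel lines} $y=\omega+te$, where $e$ is horizontal or $e=\pm E_{n+1}$. Here $\N$ is a ball in $e^\perp$. For horizontal $e$, it is either a ball above the floor or a half-ball centered on the floor. We set $\iota=0$.
\item \emph{Rays} $y=o+\mathrm e^t\omega$. Here $\N=\mathbb S^n_+$ if $o$ is on the floor, and $\N=\mathbb S^n$ if $o$ is above it. We set $\iota=1$.
\end{itemize}
Let $\partial_0\N$ be the part of $\partial\N$ whose lines lie in the floor. Put
\[
A(p)=\frac p{\sqrt{1+|p|^2}},\qquad \B(\omega,t,p)=\mathrm e^{\iota t}h-\frac{\iota n}{\sqrt{1+|p|^2}} .
\]
If $\Omega$ lies locally on the side $t<b(\omega)$ of a sheet of $\Sigma$, then
\begin{equation}\label{graph}
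-\dv A(\nabla b)=\B(\omega,b,\nabla b)+\mathrm e^{\iota b}(H-h),\qquad A(\nabla b)\cdot\bn=\cos\tilde\theta\ \text{ on }\partial_0\N,
\end{equation}
where $\bn$ is the outer normal of $\N$.

We say that $\Sigma$ is \emph{generic} for the pencil if the following holds. The points of tangency form a null set in $\Sigma$. Outside a closed $\Hs^{n-1}$-null subset of $\N$, each line does exactly one of three things:
\begin{itemize}
\item it is transversal to $\Sigma$, and it misses $\Gamma$ unless it lies in the floor;
\item it has a single tangency with $\Sigma$, which is a fold;
\item it is transversal to $\Sigma$ and crosses the floor at a point of $\Gamma$.
\end{itemize}
By the multijet transversality theorem \cite{GG}, an arbitrarily small smooth perturbation makes $\Sigma$ generic for any given countable family of pencils. Such perturbations do not affect our arguments. A closed $\Hs^{n-1}$-null set is negligible in the divergence theorem for bounded vector fields.

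Fix a starting level $t_0$ such that the points $(\omega,t_0)$ lie in the closed half-space, and at least half of them lie in $\Omega\cup T$. We always discard a null set of exceptional levels. Set
\[
\varsigma=\Hs^{n-1}\big(\Sigma\cap(\N\times\{t_0\})\big).
\]
The \emph{first exit function} $b(\omega)$ is the least $t\ge t_0$ with $(\omega,t)\notin\Omega\cup\operatorname{int}T$. For lines that cross the floor, we stop at the floor. Let $\T\subset\N$ be the set of lines which end on $T$ in this way. It can be nonempty only for downward lines and for rays from a point above the floor.

The function $b$ is piecewise smooth, and $\int|\nabla b|<\infty$ by the area formula. It jumps on a set $J$, where the line touches $\Sigma$ from inside, and on a set $J_0$, where the starting point lies on $\Sigma$. Note that $\Hs^{n-1}(J_0)\le C\varsigma$. On $J$, let $\bn$ point to the side where $b$ is larger. We mark limits from that side by $+$, and write $[\phi]=\phi^+-\phi^-$. Finally, put $\bA=A(\nabla b)$ and $\B=\B(\omega,b,\nabla b)$.

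\begin{lemma}\label{L:exit}
There is a measure $\sigma\ge0$ on $\N$ with the following property. Let $\Phi$ be Lipschitz and vanish for $\omega$ near $\partial\N\setminus\partial_0\N$, and let $\phi=\Phi(\omega,b)$. Then
\begin{equation}\label{id}
\int_\N\bA\cdot\nabla\phi+\int_J[\phi]=\int_\N\B\phi+\cos\theta\int_{\partial_0\N}\phi+\int\phi^+d\sigma+O\big((\delta+\varsigma+|\T|)\sup|\Phi|\big).
\end{equation}
If $\T=\emptyset$, then $\sigma=(1-\bA^+\cdot\bn)\Hs^{n-1}\res J$. In general, for open $O\subset\N$,
\begin{equation}\label{perT}
P(\T;O)\le C(\sigma(O)+\delta+\varsigma).
\end{equation}
The constants depend on the pencil and on a compact range for $t_0$.
\end{lemma}

\begin{proof}
Apply the divergence theorem to $\phi\bA$ on the regions where $b$ is smooth, and use \eqref{graph}. The terms $H-h$ and $\cos\tilde\theta-\cos\theta$ contribute $O(\delta)$, and the lines in $\T$ contribute $O(|\T|)$. The set $\{b=t_0\}$, its trace on $\partial_0\N$ and the set $J_0$ contribute $O(\varsigma)$, by the relative isoperimetric and trace inequalities.

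On the lower side of $J$, the exit point approaches a fold and $b$ increases like $-\sqrt{\operatorname{dist}(\cdot,J)}$. Thus $\bA^-=\bn$, and the contribution of $J$ is
\[
(\phi^-\bA^--\phi^+\bA^+)\cdot\bn=-[\phi]+\phi^+(1-\bA^+\cdot\bn).
\]

It remains to consider the set $K$ where the exit point crosses $\Gamma$, passing from $T$ to $\Sigma$. There $b$ is the minimum of two smooth functions. Its gradient changes from $p$ to $p-s\bn$, where $s>0$ and $\bn$ points out of $\T$. The contribution is $\phi\,(A(p)-A(p-s\bn))\cdot\bn$, and the factor multiplying $\phi$ is nonnegative. Let $\sigma$ be the sum of the two measures found on $J$ and $K$. This proves \eqref{id}.

On $\T$ we have $|\nabla b|\le C$. So $\sigma$ has density at least $c$ on $J\cap\partial\T$. On $K$ its density is at least $c\min\{s,1\}\ge c(\pi-\tilde\theta)$. The part of $\Gamma$ where $\tilde\theta>(\pi+\theta)/2$ has measure at most $C\delta$. Since $\partial\T\subset J\cup K\cup J_0$ up to a null set, \eqref{perT} follows.
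\end{proof}

\subsection{An identity for horizontal chords}
Let $e$ be horizontal. A line parallel to $e$ meets $\Omega$ in finitely many chords $(a,b)$. At a fold $t_*$ where the line touches $\Sigma$ from inside, let $(a,b)$ be the chord passing through $t_*$. Let $\bn$ point to the side on which this chord does not split, and put $\alpha=A(\nabla a)\cdot\bn$ and $\beta=A(\nabla b)\cdot\bn$. Let $\mathcal C$ be the projection of the set of these folds.

\begin{lemma}\label{L:chord}
We have
\[
\int\sum_{\rm chords}(\nabla a+\nabla b)\cdot\big(A(\nabla a)+A(\nabla b)\big)
+\int_{\mathcal C}\big((b-t_*)(1+\alpha)+(t_*-a)(1-\beta)\big)\le2R\delta ,
\]
and all the integrands are nonnegative.
\end{lemma}

\begin{proof}
The signs follow from $|A|\le1$ and from the fact that $A$ is odd and monotone.

Let $m=(a+b)/2$, and apply the divergence theorem to $\sum m\,(A(\nabla a)+A(\nabla b))$ on $e^\perp\cap\{z>0\}$. The field $A(\nabla a)+A(\nabla b)$ has divergence $H(a)-H(b)$, and its normal component on the floor is $\cos\tilde\theta(b)-\cos\tilde\theta(a)$. Both ends of a chord have the same height. So these terms contribute at most $R\delta$.

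At a fold where a chord shrinks to a point, $A(\nabla a)+A(\nabla b)\to0$ and there is no jump. At a point of $\mathcal C$, the chord splits into two, with midpoints $m_1=(a+t_*)/2$ and $m_2=(t_*+b)/2$. At their inner ends $A$ tends to $\bn$ and $-\bn$ respectively. The jump term is
\[
m_1(\alpha+1)+m_2(\beta-1)-m(\alpha+\beta)=-\tfrac12(b-t_*)(1+\alpha)-\tfrac12(t_*-a)(1-\beta).\qedhere
\]
\end{proof}

Such a fold produces a jump of the first exit function precisely when $a<t_0<t_*$, and the density of $\sigma$ there is $1-\beta$. Writing $\sigma_{t_0}$ for the measure in Lemma \ref{L:exit}, we obtain, for horizontal pencils,
\begin{equation}\label{avg}
\int\sigma_{t_0}(\N)\,dt_0\le2R\delta .
\end{equation}

\subsection{Proof of Theorem \ref{T:rigid}}
We may assume that each $\Sigma_k$ is generic for $\pm E_{n+1}$ and for a countable dense symmetric set $\mathcal E$ of horizontal directions. By Lemma \ref{L:basic} and (A), along a subsequence $\Omega_k\to\Omega_\infty$ in $L^1$, and $\Sigma_k$ converges to an integral varifold $V$ in $\R^{n+1}$. Let $\mu$ be its weight and $M$ its support.

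Inequality \eqref{sob} passes to the limit. For $v(\rho)=\mu(B_\rho(y))$ it gives $v^{1-1/n}\le C(v'+v)$, so $\mu$ has positive lower density at every point of $M$. Hence $M$ is rectifiable and $\mu\ge\Hs^n\res M$. Up to a null set, $\Omega_\infty$ is a union of connected components of $\{z\ge0\}\setminus M$. Let $U$ be one of them.

\medskip
\noindent\textbf{Step 1.} \emph{First exit functions converge.}
Let $e\in\mathcal E\cup\{\pm E_{n+1}\}$, and let $\overline\N\times[t_1,t_2]\subset U$ be a box. The area of $\Sigma_k$ in the box tends to zero. By the coarea formula we can choose starting levels $t_k\in(t_1,\frac{t_1+t_2}2)$ with $\varsigma_k\to0$. If $e$ is horizontal, \eqref{avg} lets us also require $\sigma_k(\N)\to0$ for both $e$ and $-e$.

Let $b_k$ be the first exit functions, and let $\zeta\ge0$ be a cutoff in $\N$. Testing \eqref{id} with $\zeta(b_k-R)\le0$ bounds $b_k$ in $BV_{loc}$. So we may assume $b_k\to b$ in $L^1$. We claim that $b$ agrees almost everywhere with the first exit function $b^U$ of $U$.

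We have $b\ge b^U$, because the area of $\Sigma_k$ tends to zero on compact subsets of $U$. For the converse we make an observation. Let $\chi\ge0$ be continuous with compact support, and let $n_k(\omega)$ be the sum of $\chi$ over the points of $\Sigma_k$ on the line $\omega$. By varifold convergence and the area formula, $n_k$ converges weakly to the corresponding sum for $V$. By \eqref{count}, the $n_k$ are equi-integrable. Hence:

\smallskip
$(*)$ \emph{If $n_k=0$ on a fixed set $Z\subset\N$ outside a set of measure $o(1)$, then almost every line in $Z$ misses $M\cap\{\chi>0\}$.}
\smallskip

Apply this to $Z=\{b^U<t<t'<b\}$, with $\chi$ positive on $\N\times[t_2,t]$ and supported between the levels $\frac{t_1+t_2}2$ and $t'$. Every line in $Z$ meets $M$ at $b^U$. So $|Z|=0$, and the claim follows.

\medskip
\noindent\textbf{Step 2.} \emph{$U$ is a body of revolution.}
Let $e\in\mathcal E$, and pass to a weak limit $\bA_k\rightharpoonup\bA$. For $\zeta\in C_c^\infty(\N)$, $\zeta\ge0$, and smooth $g$, identity \eqref{id} gives
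\begin{equation}\label{test}
\int\zeta\,\bA_k\cdot\nabla(b_k-g)+\int_J\zeta[b_k]=\int(b-g)(h\zeta-\bA\cdot\nabla\zeta)+o(1).
\end{equation}
By convexity and lower semicontinuity,
\[
\int\zeta\sqrt{1+|Db|^2}-\int\zeta\sqrt{1+|Dg|^2}\le\int(b-g)(h\zeta-\bA\cdot\nabla\zeta).
\]
This extends to bounded $g\in BV$ by approximation. Taking $g=b$ outside $\{\zeta=1\}$ shows that $b$ is a local minimizer as in (D). Thus $b$ is smooth.

Now take $g=b$ in \eqref{test}, and subtract $\int\zeta A(\nabla b)\cdot D(b_k-b)$, which tends to zero. We get $\int\zeta(\bA_k-A(\nabla b))\cdot\nabla(b_k-b)\to0$. So $\nabla b_k\to\nabla b$ in measure. Passing to the limit in \eqref{id},
\begin{equation}\label{limeq}
-\dv A(\nabla b)=h\ \text{ in }\N,\qquad A(\nabla b)\cdot\bn=\cos\theta\ \text{ weakly on }\partial_0\N .
\end{equation}

The same applies to the other ends $a_k\to a$ of the chords. Lemma \ref{L:chord} gives $\nabla(a+b)=0$. So the midpoint of the chord of $U$ through a point is locally constant almost everywhere, and therefore constant on $U$. Thus almost every line parallel to $e$ meets $U$ in at most one interval, centered on a fixed hyperplane. This hyperplane contains the barycenter of $U$. Since $\mathcal E$ is dense, $U$ agrees up to a null set with
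\[
\widetilde U=\{|x-x_0|<r(z),\ z\in I\},
\]
where $I$ is the interval of heights of $U$. Let $z_-<z_+$ be its endpoints.

By \eqref{limeq}, $r$ is smooth and positive on $(z_-,z_+)$, and the lateral surface $S$ has $H=h$. Writing $\nu_z=\cos\psi$ on $S$, with $\psi\in(0,\pi)$, this means
\begin{equation}\label{ode}
r'=-\cot\psi,\qquad \Big(r^{n-1}\sin\psi-\frac{hr^n}n\Big)'=\frac{\kappa r^n}n .
\end{equation}
If $0\in I$, then $r(0+)>0$ and $\psi(0+)=\theta$.

We have $\partial\widetilde U\cap\{z>0\}\subset M$. In particular $|S|<\infty$, so $r^n$ has bounded variation and $r$ has limits at $z_\pm$. Moreover, $M\cap\widetilde U$ has null projection in every direction of $\mathcal E$. So its tangent plane is horizontal almost everywhere.

\medskip
\noindent\textbf{Step 3.} \emph{$U$ has no flat end, except for a wetted base.}
Use $X=\xi(z)E_{n+1}$ in \eqref{fv}, with $\xi(0)=0$ and $\xi'\ge0$. In the limit,
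\[
\int_S\xi'\sin^2\psi\le\int_{\Omega_\infty}(h\xi'-\kappa\xi)\le\int_{\Omega_\infty}h\xi' .
\]
Thus $0<r^{n-1}\sin\psi\le C\max\{h,0\}$ on $(z_-,z_+)$, and $h>0$ on $[z_-,z_+)$. If $r(z_+)>0$ and $h(z_+)=0$, then $|r'|\ge c/(z_+-z)$ near $z_+$. This contradicts bounded variation.

Suppose now that $r(z_+)>0$, or that $z_-\notin I$ and $r(z_-)>0$. Then the corresponding end of $\widetilde U$ is a horizontal disc contained in $M$, and $h>0$ near it. Apply Step 1 to a small box near the center of the disc, with $e=\pm E_{n+1}$ pointing towards it. From the box up to and including the disc, the tangent planes of $V$ are horizontal. Since $b_k\to b^U$, varifold convergence gives $\int_\N|\bA_k|^2\to0$.

We also have $|\T_k|\to0$. This is clear if the disc is above the floor. Otherwise, testing \eqref{id} with cutoffs bounds $\sigma_k$ locally, and \eqref{perT} lets us assume $\T_k\to\T$ in $L^1$. A line in $\T_k$ does not meet $\Sigma_k$ below the box, while every line meets $M$ on the floor. So $|\T|=0$ by $(*)$.

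Testing \eqref{id} with $\zeta\ge0$ and using $\sigma_k\ge0$, we get $\int h(\omega,b^U)\,\zeta\le0$. This is a contradiction. Hence $r(z_+)=0$, and either $r(z_-)=0$ or $0\in I$.

\medskip
\noindent\textbf{Step 4.} \emph{$\widetilde U$ is an equilibrium.}
By \eqref{ode} and $r(z_+)=0$,
\[
r^{n-1}\sin\psi=\frac{hr^n}n-\frac\kappa n\int_z^{z_+}r^n .
\]
So $\sin\psi\le Cr$, and near $z_+$ the profile is a graph over $r$. If $\kappa=0$, it is a circular arc of radius $n/\lambda$. If $\kappa>0$, it solves \eqref{apex} after scaling. Here $u_0>0$, since for $u_0=0$ the only solution is flat.

If $r(z_-)=0$, the last display gives $\kappa|U|=0$, so $\kappa=0$ and $\widetilde U$ is a ball. Otherwise $\widetilde U$ is a sessile drop. There are at most two possible volumes, so $\Omega_\infty$ is a finite union of disjoint equilibria $D_i$.

\medskip
\noindent\textbf{Step 5.} \emph{No area is lost.}
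Two of the $S_i$ share at most one point. So $\mu'=\mu-\sum\Hs^n\res S_i$ is nonnegative. Comparing \eqref{mink} with the same formula for the $D_i$,
\[
\mu'(\R^{n+1})=\lim_k\cos\theta\Big(|T(\Omega_k)|-\sum_i|T_i|\Big).
\]
If $\xi(0)=1$, then $|T|=\int_\Sigma\xi(z)\nu_z-\int_\Omega\xi'(z)$ for every drop. Take $0\le\xi\le1$, let $k\to\infty$, and then shrink the support of $\xi$ to $\{0\}$. This gives $\limsup\big||T(\Omega_k)|-\sum|T_i|\big|\le\mu'(\{z=0\})$. Since $|\cos\theta|<1$, we conclude that $\mu'=0$. \qed

\section{Quantitative stability}\label{S:stab}

\subsection{Strategy of the proof}
Suppose that Theorem \ref{T:main} fails. Then there are $\Omega_k$ and $\lambda_k\to\lambda$ such that the infimum of the left side of \eqref{main} exceeds $k\delta_k$. Taking $L=0$ and using \eqref{mink}, we see that $\delta_k\to0$. Let $D_1,\dots,D_L$ be given by Theorem \ref{T:rigid}. We shall prove \eqref{main} along a subsequence, with $C$ independent of $k$. We usually omit the index $k$.

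Let $o_i$ be the center of $T_i$, or the center of $D_i$ if it is a ball. Consider the rays from $o_i$, with base $\N_i$. After a small perturbation, $\delta_k>0$ and $\Sigma_k$ is generic for these pencils.

Fix $\rho_0$ such that $B_{2\rho_0}(o_i)$ does not meet $S_i$. The function $v(\rho)=|\Sigma\cap B_\rho(o_i)|$ tends to zero for $\rho\le\rho_0$, so \eqref{sob} gives $v^{1-1/n}\le C(v'+\delta)$. If $v(\rho_0/2)^{1-1/n}>2C\delta$, then $(v^{1/n})'\ge c$ on $(\rho_0/2,\rho_0)$, which is impossible for large $k$. So $v(\rho_0/2)\le C\delta$. We can therefore choose a starting radius in $(\rho_0/4,\rho_0/2)$ with $\varsigma\le C\delta$. Let $b_i$, $\sigma_i$ and $\T_i$ be given by Lemma \ref{L:exit}.

The function $b_i$ converges in measure to the logarithm of the radial function of $D_i$. The lower bound holds because the area of $\Sigma$ tends to zero on compact subsets of $D_i\cup\operatorname{int}T_i$. The upper bound holds because $\Omega\to\bigcup D_j$ in $L^1$, and almost every ray leaves $\bigcup\overline{D_j}$ when it crosses $S_i$. In particular $|\T_i|\to0$, and \eqref{perT} together with the isoperimetric inequality gives
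\begin{equation}\label{smallT}
|\T_i|\le o(1)\big(\sigma_i(\N_i)+\delta\big).
\end{equation}

By Proposition \ref{P:sessile} and the implicit function theorem, there are equilibria $D_i^k\to D_i$ of pressure $\lambda_k$, with logarithmic radial functions $\bar b_i$, such that
\[
f_i=b_i-\bar b_i
\]
is orthogonal in $L^2(\N_i)$ to the Jacobi fields of $D_i$, written as variations of the logarithmic radial function. The functions $f_i$ are uniformly bounded and tend to zero in $L^1$. Put
\[
\gamma_i=\min\{|\nabla f_i|,1\},\qquad \eps=\delta+\sum_i\int_{\N_i}(|f_i|+\gamma_i).
\]
We first derive estimates for $f_i$ in terms of $\eps$. We then use Minkowski's formula to show that $\sigma_i$ and the remaining area are of size $O(\delta)+o(\eps)$. Finally, nondegeneracy gives $\eps\le C\delta$.

\subsection{Gradient estimates for the visible graphs}
Drop the index $i$. Write $\bar\bA=A(\nabla\bar b)$ and $\bar\B=\B(\omega,\bar b,\nabla\bar b)$. The function $\bar b$ satisfies \eqref{graph} with $H=h$ and $\tilde\theta=\theta$. Subtracting its weak formulation from \eqref{id}, we get
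\begin{equation}\label{diff}
\int(\bA-\bar\bA)\cdot\nabla\phi+\int_J[\phi](1-\bar\bA\cdot\bn)=\int(\B-\bar\B)\phi+\int\phi^+d\sigma+O\big((\delta+|\T|)\sup|\Phi|\big).
\end{equation}
Here $|\B-\bar\B|\le C(|f|+\gamma)$. Taking $\phi=1$ and using \eqref{smallT},
\[
\sigma(\N)\le C\eps,\qquad |\T|=o(\eps).
\]

Let $q=\min\{|\nabla f|,|\nabla f|^2\}$. Since $\nabla\bar b$ is bounded, $(\bA-\bar\bA)\cdot\nabla f\ge cq$ and $1-\bar\bA\cdot\bn\ge c$. So for nondecreasing Lipschitz $\Psi$, the choice $\phi=\Psi(f)$ gives
\begin{equation}\label{cacc}
\int\Psi'(f)\,q+\int_{J\cup J_0}\big|[\Psi(f)]\big|\le C\eps\sup|\Psi| .
\end{equation}
In particular, the truncation $f^s=\max\{-s,\min\{f,s\}\}$ satisfies
\begin{equation}\label{trunc}
\int_{\{|f|<s\}}q+\int_{J\cup J_0}\big|[f^s]\big|\le Cs\eps .
\end{equation}
Since $f\to0$ in measure, it follows that $\eps\to0$. Taking $s$ large, it also follows that
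\begin{equation}\label{bv}
\|f\|_{BV(\N)}\le C\eps .
\end{equation}
The Sobolev inequality now gives
\begin{equation}\label{tail}
|\{|f|\ge s\}|\le C(\eps/s)^{n/(n-1)} .
\end{equation}
Apply \eqref{trunc} and \eqref{tail} with $s=K\eps$, and use $\gamma^2\le q$. We obtain
\[
|\{\gamma>\ell\eps\}|\le CK\ell^{-2}+CK^{-n/(n-1)}.
\]
For $K=\ell^{2(n-1)/(2n-1)}$ the right side is $C\ell^{-2n/(2n-1)}$. Hence
\begin{equation}\label{equi}
\gamma/\eps\ \text{ is bounded in }L^p(\N)\text{ for some }p>1 .
\end{equation}

\subsection{The Minkowski formula}
Fix a small $s>0$. Below, $C$ and $c$ do not depend on $s$, while the terms $o(\cdot)$ refer to $k\to\infty$ with $s$ fixed. Set
\[
\tilde b_i=\bar b_i+f_i^s,\qquad G_i=\{t<\tilde b_i(\omega)\}.
\]
For large $k$, the set $G_i$ lies in the closed half-space. Let $T_i'$ be its base if $D_i$ is sessile, and $T_i'=\emptyset$ otherwise. Let $\Sigma_i\subset\Sigma$ be the set of first exit points with $|f_i|<s$, and put $\Sigma'=\Sigma\setminus\bigcup\Sigma_i$.

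\begin{proposition}\label{P:mink}
We have
\begin{equation}\label{key}
\sum_i\sigma_i(\N_i)+|\Sigma'|\le C\delta+Cs\eps+o(\eps).
\end{equation}
\end{proposition}

\begin{proof}
Test \eqref{id} with $\phi=\mathrm e^{n\tilde b_i}$, which is bounded below by a positive constant. Where $|f_i|<s$,
\[
\bA\cdot\nabla\phi-\B\phi=n\mathrm e^{nb_i}\sqrt{1+|\nabla b_i|^2}-\mathrm e^{(n+1)b_i}h ,
\]
and the first term is $n$ times the area element. The set $\{|f_i|\ge s\}\cup\T_i$ has measure $o(\eps)$ by \eqref{tail}, and the integrand is bounded on it. The jump term is at most $Cs\eps$ by \eqref{trunc}.

Moreover $\int_{\partial_0\N_i}\phi=n|T_i'|$. Since $o_i$ is on the floor unless $\kappa=0$, we have $\dv(h(y-o_i))=w$, and so $\int_{\N_i}\mathrm e^{(n+1)\tilde b_i}h(\omega,\tilde b_i)=\int_{G_i}w$. Hence
\begin{equation}\label{each}
n\big(|\Sigma_i|-\cos\theta\,|T_i'|\big)-\int_{G_i}w\ge c\,\sigma_i(\N_i)-C\delta-Cs\eps-o(\eps).
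\end{equation}

Next we bound the overlaps. At a common point of $S_i$ and $S_j$ the two outer normals differ, because $D_i\cap D_j=\emptyset$. For small $s$ and large $k$, every point of $\Sigma_i\cap\Sigma_j$ is close to such a common point. So there $|\nabla f_i|\ge c$ or $|\nabla f_j|\ge c$. By \eqref{trunc},
\begin{equation}\label{overlap}
|\Sigma_i\cap\Sigma_j|\le Cs\eps\qquad(i\ne j).
\end{equation}

Let $\chi=1_\Omega-\sum1_{G_i}$, and let $|D\chi|$ denote its total variation in $\R^{n+1}_+$. The boundary of $G_i$ in $\R^{n+1}_+$ has three parts. These are $\Sigma_i$, with the same normal as $\Omega$; the graph over $\{|f_i|\ge s\}$; and the walls over the jumps of $f_i^s$. Therefore
\begin{equation}\label{Dchi}
|D\chi|\le|\Sigma'|+Cs\eps+o(\eps).
\end{equation}
The trace of $\chi$ on the floor has $L^1$ norm at most $|D\chi|$. If $D_i$ is a ball, the trace of $G_i$ has measure at most $C|\T_i|$. Also $|\{\chi\neq0\}|\to0$. The trace, H\"older and Sobolev inequalities thus give
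\begin{equation}\label{rest}
\Big\|1_T-\sum_i1_{T_i'}\Big\|_{L^1}\le|D\chi|+o(\eps),\qquad \|\chi\|_{L^1}\le o(1)\,|D\chi| .
\end{equation}

Sum \eqref{each} over $i$, and use \eqref{mink} and \eqref{overlap}--\eqref{rest}:
\[
R\delta\ge n\big(|\Sigma|-\cos\theta\,|T|\big)-\int_\Omega w
\ge c\sum_i\sigma_i(\N_i)+\big(n(1-|\cos\theta|)-o(1)\big)|\Sigma'|-C\delta-Cs\eps-o(\eps).
\]
Since $|\cos\theta|<1$, this proves \eqref{key}.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
We claim that $\eps\le C\delta$. Otherwise $\delta/\eps\to0$ along a subsequence. Letting $k\to\infty$ and then $s\to0$ in \eqref{key}, we find $\sigma_i(\N_i)=o(\eps)$.

Drop the index $i$ again. By \eqref{bv} and \eqref{equi}, we may assume
\[
f/\eps\to g\ \text{ in }L^1,\qquad 1_{\{|\nabla f|\le1\}}\nabla f/\eps\rightharpoonup Y\ \text{ in }L^p .
\]
For fixed $s$, \eqref{tail} gives $f^s/\eps\to g$ in $L^1$. By \eqref{trunc} and \eqref{tail}, the measure $Df^s$ differs from $1_{\{|\nabla f|\le1\}}\nabla f$ by at most $Cs\eps+o(\eps)$ in mass. Since $s$ is arbitrary, $g\in W^{1,p}(\N)$ and $\nabla g=Y$.

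Take a smooth function $\phi=\phi(\omega)$ on $\overline\N$ in \eqref{diff}. The set $\{|f|\ge s\}$ contributes $o(\eps)$. On $\{|f|<s\}$,
\[
\bA-\bar\bA=DA\,\nabla f+O(q),\qquad \B-\bar\B=\B_tf+\B_p\cdot\nabla f+O(s|f|+q),
\]
where the derivatives are evaluated along $\bar b$. Divide by $\eps$, let $k\to\infty$, and then let $s\to0$. By \eqref{trunc},
\[
\int_\N DA\,\nabla g\cdot\nabla\phi=\int_\N(\B_tg+\B_p\cdot\nabla g)\phi ,
\]
with coefficients evaluated on $D_i$. This is the weak form of the linearization of \eqref{graph}, including the boundary condition. By elliptic regularity $g$ is smooth, so it is a Jacobi field. It is also orthogonal to all Jacobi fields. Hence $g=0$.

Now for any $K>0$, \eqref{trunc} with $s=K\eps$ gives
\[
\frac1\eps\int\gamma\le C\sqrt K+\int_{\{|f|\ge K\eps\}}\frac\gamma\eps .
\]
The last integral tends to zero by \eqref{equi}, because $f/\eps\to0$ in measure. As $K$ is arbitrary, $\int(|f_i|+\gamma_i)=o(\eps)$ for every $i$. This contradicts the definition of $\eps$, and the claim follows.

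Fix a small $s$. By \eqref{key} and \eqref{overlap}--\eqref{rest}, the quantities $|\Sigma'|$, $|\Sigma_i\cap\Sigma_j|$, $\|\chi\|_{L^1}$ and $\|1_T-\sum1_{T_i'}\|_{L^1}$ are all at most $C\delta$. By \eqref{bv} and the trace inequality, $G_i$ and $T_i'$ differ from $D_i^k$ and its wetted region by sets of measure at most $C\delta$.

Finally, let $F$ be as in \eqref{main}. In the coordinate $\omega$, the integrands of $F(y,\nu)$ on $\Sigma_i$ and on the free surface of $D_i^k$ differ by at most $C(|f_i|+|\nabla f_i|)$. The omitted set $\{|f_i|\ge s\}\cup\T_i$ has measure at most $C\delta$. So \eqref{main} holds for the equilibria $D_i^k$, with $C$ independent of $k$. This contradicts the choice of $\Omega_k$ and completes the proof. \qed

\end{document}
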